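# The Strong Atiyah Conjecture for mapping class groups, Out(Fₙ) and GLₙ(ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Strong Atiyah Conjecture over $\mathbb C$ for mapping class groups of orientable surfaces, for automorphism and outer automorphism groups of right-angled Artin groups, for $\mathrm{SL}_n(\mathbb Z)$, and for all compact $p$-adic analytic groups. The main new tools are an analogue of Moody's induction theorem for Iwasawa algebras and a Nielsen realisation theorem for pro-$p$ surface groups.

## 1. Introduction

Let $\Gamma$ be a group with a bound on the orders of its finite subgroups, and let $\operatorname{lcm}(\Gamma)$ be the least common multiple of these orders. Write $\operatorname{rk}_\Gamma(A)$ for the von Neumann rank of a matrix $A$ over $\mathbb C\Gamma$. The **Strong Atiyah Conjecture** over $\mathbb C$ asserts that
$$\operatorname{lcm}(\Gamma)\cdot\operatorname{rk}_\Gamma(A)\in\mathbb Z\qquad\text{for every }A.$$

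### Previous results

The conjecture is known for free and elementary amenable groups [Li], braid groups [LS], virtually compact special groups [Schr], locally indicable groups [JL], and torsion-free compact $p$-adic analytic groups [FL], among others. In several cases the passage to complex coefficients is due to Jaikin-Zapirain [J].

The conjecture is not known to pass to finite extensions. Farkas and Linnell [FL] proved it for suitable congruence subgroups of $\mathrm{GL}_n(\mathbb Z)$. In 2026, Fisher and Ng [FN] proved it for certain torsion-free finite-index subgroups of mapping class groups and of outer automorphism groups of right-angled Artin groups. For the full groups these results bound the denominators, but not by the conjectured number. Fisher and Ng record the conjecture as open even for $\mathrm{GL}_n(\mathbb Z)$.

The gap can be large. For a closed surface of genus $g\ge2$, their bounds $|\mathrm{Sp}_{2g}(\mathbb F_\ell)|$, with $\ell$ an odd prime, are all divisible by $8^g$. Every prime power dividing the conjectured bound is at most $84(g-1)$.

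### New results

**Theorem A.** *The Strong Atiyah Conjecture over $\mathbb C$ holds for:*

1. *the mapping class group $\operatorname{Mod}(S)$ of every compact connected oriented surface $S$, possibly with boundary and finitely many interior marked points;*
2. *$\operatorname{Aut}(\pi)$ and $\operatorname{Out}(\pi)$ for every finitely generated right-angled Artin group $\pi$, in particular $\operatorname{Aut}(F_n)$, $\operatorname{Out}(F_n)$ and $\mathrm{GL}_n(\mathbb Z)$;*
3. *$\mathrm{SL}_n(\mathbb Z)$;*
4. *every compact $p$-adic analytic group, regarded as a discrete group.*

Mapping classes preserve orientation, fix the boundary pointwise, and may permute marked points.

The proof rests on two further theorems. The first is an analogue of Moody's theorem [Mo] on virtually polycyclic groups.

**Theorem B.** *Let $G$ be a $p$-adic analytic pro-$p$ group and $k$ a finite field of characteristic $p$. The Grothendieck group $G_0(k[[G]])$ of finitely generated modules is generated by the modules $k[[G/F]]$ with $F\le G$ finite. Moreover, $K_i(k[[G]])=0$ for $i<0$.*

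**Theorem C.** *Let $\Pi$ be the pro-$p$ completion of the fundamental group of the closed oriented surface $S_g$, $g\ge2$. Let $P\le\operatorname{Out}(\Pi)$ be a finite $p$-group acting trivially on $H_2(\Pi,\mathbb Z_p)$. Then $P$ is conjugate in $\operatorname{Out}(\Pi)$ to the image of a finite group of orientation-preserving homeomorphisms of $S_g$.*

The strategy comes from Schick [S] and Linnell–Schick [LS]. One reduces to Sylow subgroups, shows that pro-$p$ completion creates no new torsion, and then finds a tractable quotient with no new torsion. Their quotients are amenable. Ours are $p$-adic analytic, as in [FL, FN], but they contain torsion. Theorem B handles these quotients, and Theorem C controls the torsion for mapping class groups.

## 2. Permutation modules

Fix a prime $p$ and a finite field $k$ of characteristic $p$. Modules over completed group algebras are profinite, and tensor products are completed. Induction from a closed subgroup is exact, preserves projectives, and is left adjoint to restriction [RZ].

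A $k[[G]]$-module is **basic** if it has the form $\operatorname{Ind}_F^GV$, where $F$ is finite and acts trivially on the profinite vector space $V$. All profinite groups and spaces below are countably based.

**Lemma 2.1.** *Let $G$ be a pro-$p$ group with finitely many conjugacy classes of finite subgroups. Let $X$ be a profinite $G$-space with finite stabilisers, and let $X'\subseteq X$ be closed and invariant. Then $k[[X]]/k[[X']]$ has a finite filtration with basic quotients $\operatorname{Ind}_F^GV$, where each $F$ is the stabiliser of a point of $X\setminus X'$.*

*Proof.* Put $X_j=X'\cup\{x:|G_x|\ge p^j\}$. This is the union of $X'$ and finitely many sets $G\cdot X^F$, so it is closed. It equals $X'$ for large $j$.

Write $X_j\setminus X_{j+1}$ as a countable disjoint union of invariant compact open subsets $Y$. Then
$$k[[X_j]]/k[[X_{j+1}]]\cong\prod_Y k[[Y]].$$
Each $Y$ is the disjoint union of the spaces $G\times_{N_G(F)}Y^F$, over the conjugacy classes of subgroups $F$ of order $p^j$. The group $N_G(F)/F$ acts freely on $Y^F$. Free profinite actions have continuous sections [RZ, §5.6], so each of these spaces has the form $G/F\times T$. Since induction commutes with products, the lemma follows. ∎

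Call a pro-$p$ group $G$ **virtually FP** if it has an open normal subgroup $N$ such that $k$ has a finite resolution by finitely generated free $k[[N]]$-modules. The Hochschild–Serre spectral sequence and [Ev] then show that $H^*(G,\mathbb F_p)$ is a finitely generated algebra. By Minh–Symonds [MS], this implies that $G$ has finitely many conjugacy classes of finite subgroups.

The next lemma uses Serre's tensor induction argument; compare [Sy].

**Lemma 2.2.** *Let $G$ be virtually FP and let $M$ be a $k[[G]]$-module.*

*(a) In the bounded derived category, $M$ lies in the triangulated subcategory generated by the basic modules.*

*(b) If $M$ is projective over every finite subgroup, then $M$ has finite projective dimension.*

*(c) Let $X$ be a nonempty profinite $G$-space on which every nontrivial finite subgroup has exactly one fixed point. Then $\ker(k[[X]]\to k)$ is projective over every finite subgroup, and has finite projective dimension.*

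*Proof.* Put $Q=G/N$ and embed $G$ in $W=N\wr Q$. The $|Q|$-fold tensor power of a finite free resolution of $k$ over $N$ is a finite resolution of $k$ over $W$. Its terms are free over $k[[N^Q]]$, with finite bases that $Q$ permutes up to sign. A $p$-group has no nontrivial character with values in $k^\times$. Hence the terms are finite sums of modules $k[[W/L]]$ with $L\le Q$.

Restrict to $G$, apply Lemma 2.1, and tensor with $M$. This places $M$ in the triangulated subcategory generated by the modules
$$M\otimes\operatorname{Ind}_F^GV\cong\operatorname{Ind}_F^G(M\otimes V).$$
Filtering $M$ by powers of the nilpotent augmentation ideal of $kF$ gives (a). Under the hypothesis of (b), these modules are projective, which gives (b).

In (c), a finite subgroup $F\ne1$ acts freely away from its fixed point $x$. Over $F$, the kernel is isomorphic to $k[[X]]/kx$, which is projective by Lemma 2.1 applied to $F$. Now use (b). ∎

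## 3. The induction theorem

In this section $G$ is a $p$-adic analytic pro-$p$ group. We use the following standard facts from Lazard's theory; see [DDMS, FL]. The ring $k[[G]]$ is Noetherian and local, and $G$ has an open normal uniform subgroup $N$. The graded ring of $k[[N]]$ for its augmentation ideal is a commutative polynomial ring generated in degree one. Thus $k[[N]]$ is a domain of finite global dimension, and $G$ is virtually FP.

For a closed subgroup $H\le G$, let $\mathcal D(H)$ be the bounded derived category of finitely generated $k[[H]]$-modules. It is a full subcategory of the bounded derived category of profinite modules. For finite $F\le H$,
$$\operatorname{Hom}^*_{\mathcal D(H)}(k[[H/F]],Y)=H^*(F,Y).$$

We first show that permutation modules generate $\mathcal D(G)$ up to direct summands. This alone does not determine $G_0$. We then use negative $K$-theory to deal with the summands.

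### 3.1 Generation up to summands

**Lemma 3.1.** *Let $F\le G$ be finite. There is an open normal subgroup $N\le G$ with the following property. If $B=k[[N]]^F$ is the ring of invariants under conjugation, then $H^*(F,Y)$ is a Noetherian graded module over $H^{\mathrm{ev}}(F,k)\otimes B$ for every $Y\in\mathcal D(G)$.*

*Proof.* Choose an open normal uniform subgroup $N_0$, and let $L$ be $N_0$ with its additive structure. Choose $s$ with $p^s>|F|$ and put $N=N_0^{p^s}$.

The map $x\mapsto x^{p^s}$ is an $F$-equivariant homeomorphism $L\to N$. It induces a group isomorphism $L/p^sL\cong N/N^{p^s}$ [DDMS, §4.3]. We obtain an $F$-equivariant linear isomorphism
$$\theta:k[[L]]\longrightarrow k[[N]]$$
which induces a ring isomorphism modulo the $p^s$-th powers of the augmentation ideals.

Let $J$ be the augmentation ideal of $k[[N]]$, let $R=\operatorname{gr}k[[N]]$, and give $B$ the induced filtration. Given $x\in R_1$, lift it to the augmentation ideal of the commutative ring $k[[L]]$. The elementary symmetric functions of the $F$-translates of this lift are invariant, so $\theta$ sends them into $B$. Since $|F|<p^s$, all coefficients of $\prod_{f\in F}(T-fx)$ therefore lie in $\operatorname{gr}B$.

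It follows that $R$ is a finite module over $\operatorname{gr}B$. By the Artin–Tate lemma, $\operatorname{gr}B$ is a finitely generated commutative algebra.

By long exact sequences, it suffices to treat a finitely generated module $Y=M$. Its $J$-adic graded module is finite over $\operatorname{gr}B$. Evens' finiteness theorem [Ev] therefore shows that $H^*(F,\operatorname{gr}M)$ is Noetherian over $H^{\mathrm{ev}}(F,k)\otimes\operatorname{gr}B$.

Filter $H^*(F,M)$ by the images of $H^*(F,J^iM)$. The associated graded module is a quotient of the submodule
$$\bigoplus_i\operatorname{im}\bigl(H^*(F,J^iM)\to H^*(F,J^iM/J^{i+1}M)\bigr)$$
of $H^*(F,\operatorname{gr}M)$, so it is Noetherian.

Consequently, any graded submodule $U\subseteq H^*(F,M)$ contains a finitely generated graded submodule $U'$ with $\operatorname{gr}U'=\operatorname{gr}U$. In each cohomological degree the filtration defines the profinite topology, and $U'$ is compact and dense in $U$. Hence $U'=U$. ∎

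**Proposition 3.2.** *The modules $k[[G/E]]$, with $E$ elementary abelian, generate $\mathcal D(G)$ as a thick subcategory.*

*Proof.* Call a morphism a *ghost* if it induces zero on $H^*(F,-)$ for every finite $F$. There are finitely many conjugacy classes of such $F$. By Lemma 3.1, each $Y\in\mathcal D(G)$ thus receives a map from a finite sum of shifts of modules $k[[G/F]]$ that is surjective on every $H^*(F,-)$. The map from $Y$ to its cone is a ghost.

Starting with a finitely generated module $M$, we obtain ghosts
$$M=Y_0\to Y_1\to Y_2\to\cdots.$$
The fibre of each $M\to Y_n$ lies in the triangulated subcategory generated by the $k[[G/F]]$.

For a basic module there is a natural isomorphism
$$\operatorname{Hom}(\operatorname{Ind}_F^GV,Y[i])\cong\operatorname{Hom}_{\mathrm{cts}}(V,H^i(F,Y)),$$
because $\operatorname{Hom}_{\mathrm{cts}}(V,-)$ is exact on profinite vector spaces. So ghosts kill all maps from shifts of basic modules. By Lemma 2.2(a) and induction on the number of cones, a sufficiently long composite of ghosts kills all maps from $M$. Thus $M\to Y_n$ is zero for large $n$, and $M$ is a summand of its fibre.

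We pass to elementary abelian subgroups as in [Ca]. For $0\ne\lambda\in\operatorname{Hom}(F,\mathbb F_p)$, the cone of the Bockstein $\beta\lambda:k\to k[2]$ is a shift of a two-term complex
$$k[F/\ker\lambda]\longrightarrow k[F/\ker\lambda].\tag{1}$$
If $F$ is not elementary abelian, some product of these Bocksteins vanishes, by Serre's theorem [Se1]. Then $k$ is a summand of the cone of that product, and so lies in the thick subcategory generated by the $k[F/\ker\lambda]$. Induction on $|F|$ finishes the proof. ∎

### 3.2 The strata

Let $\mathcal D_r(H)\subseteq\mathcal D(H)$ be the thick subcategory generated by the $k[[H/E]]$ with $E$ elementary abelian of rank at most $r$. Then $\mathcal D_0(H)$ consists of the perfect complexes. By Proposition 3.2, $\mathcal D_r(H)=\mathcal D(H)$ for large $r$, uniformly in $H$.

For $r\ge1$, let $\mathcal Q_r(H)$ be the idempotent completion of $\mathcal D_r(H)/\mathcal D_{r-1}(H)$. For $E$ of rank $r$, let $\mathcal Q_E(H)$ be the thick subcategory of $\mathcal Q_r(H)$ generated by $k[[H/E]]$. The next lemma follows the pattern of Quillen's stratification [Q].

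**Lemma 3.3.** *We have $\mathcal Q_r(H)=\bigoplus_{(E)}\mathcal Q_E(H)$, summed over the $H$-conjugacy classes of elementary abelian subgroups of rank $r$. Induction gives an equivalence $\mathcal Q_E(N_H(E))\simeq\mathcal Q_E(H)$.*

*Proof.* Put $\varepsilon=\prod_{\lambda\ne0}\beta\lambda\in H^*(E,k)$, and define
$$T_E(Y)=H^*(E,Y)[\varepsilon^{-1}].$$
The class $\varepsilon$ restricts to zero on every proper subgroup of $E$. So $T_E$ vanishes on modules induced from proper subgroups. Lemma 2.1 gives
$$T_E(k[[X^E]])\xrightarrow{\ \cong\ }T_E(k[[X]])\tag{2}$$
for every profinite $E$-space $X$. In particular, $T_E$ vanishes on $\mathcal D_{r-1}(H)$.

By (1), the cone of $\operatorname{Ind}_E^H\varepsilon$ lies in $\mathcal D_{r-1}(H)$. Hence $\varepsilon$ acts invertibly on
$$\operatorname{Hom}^*_{\mathcal D(H)/\mathcal D_{r-1}(H)}(k[[H/E]],Y)=\varinjlim_{Y\to Y'}H^*(E,Y'),$$
where the colimit runs over maps with cone in $\mathcal D_{r-1}(H)$. Inverting $\varepsilon$ identifies this group with $\varinjlim T_E(Y')=T_E(Y)$.

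Now (2) shows that nonconjugate subgroups of rank $r$ give orthogonal generators. This proves the decomposition. Since $(H/E)^E=N_H(E)/E$, it also shows that induction is an isomorphism on graded endomorphisms of the generator. Both categories are idempotent complete, so induction is an equivalence. ∎

### 3.3 Descent

Give these categories their standard stable $\infty$-categorical enhancements, and let $\mathbf K$ denote nonconnective $K$-theory. We use three facts [Schl, BGT].

* $\mathbf K$ is invariant under idempotent completion and takes Verdier sequences to cofibre sequences.
* For a Noetherian ring $R$, the spectrum $\mathbf K(D^b(\operatorname{mod}R))$ is connective, with $\pi_0=G_0(R)$.
* The negative $K$-groups of perfect complexes over $R$ are Bass's groups $K_i(R)$. These are unchanged on factoring out a nilpotent ideal.

A $G$-map $G/H\to G/H'$ sending $H$ to $gH'$ gives the exact functor $k[[H'g^{-1}]]\otimes_{k[[H]]}-$. Multiplication in $G$ supplies associative composition isomorphisms, so these functors form a pseudofunctor on the category of orbits with closed stabilisers. They preserve the subcategories $\mathcal D_r$. We therefore have functors to spectra
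$$\mathbf S(G/H)=\mathbf K(\mathcal D(H)/\mathcal D_0(H)),\qquad \mathbf S_r(G/H)=\mathbf K(\mathcal Q_r(H)).$$
Extend them by sums to $G$-sets with closed stabilisers. No topology on these sets is used. The functor $\mathbf S$ has a finite filtration with quotients $\mathbf S_r$, $r\ge1$.

Let $\mathcal N_\bullet$ be the nerve of Brown's poset of nontrivial finite subgroups of $G$ [Br], with $G$ acting by conjugation.

**Proposition 3.4.** *The map $|\mathbf S(\mathcal N_\bullet)|\to\mathbf S(G/G)$ is an equivalence.*

*Proof.* It suffices to prove this for each $\mathbf S_r$. For $E$ of rank $r$ and closed $U$ with $E\le U\le N_G(E)$, put
$$a_n^E(N_G(E)/U)=\pi_n\mathbf K(\mathcal Q_E(U)).$$
This extends by sums to a functor on $N_G(E)$-sets whose stabilisers are closed and contain $E$. Induction gives a map, natural in the $G$-set $X$,
$$\bigoplus_{(E)}a_n^E(X^E)\longrightarrow\pi_n\mathbf S_r(X),\tag{3}$$
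where the sum is over $G$-conjugacy classes. By Lemma 3.3, this is an isomorphism. Indeed, the summands on both sides are indexed by the $G$-orbits of pairs $(x,E')$ with $E'\le G_x$ elementary abelian of rank $r$, and the map on each summand is induction from $N_{G_x}(E')$ to $G_x$.

If $E$ normalises $F$, then $FE$ is finite. The inclusions $F\le FE\ge E$ give an $N_G(E)$-equivariant contraction of $\mathcal N_\bullet^E$ by simplicial homotopies. Hence the augmented chain complex $a_n^E(\mathcal N_\bullet^E)\to a_n^E(\mathrm{pt})$ is exact.

By (3), the augmented complex $\pi_n\mathbf S_r(\mathcal N_\bullet)\to\pi_n\mathbf S_r(G/G)$ is exact for every $n$. The skeletal spectral sequence converges because $\mathcal N_\bullet$ is finite-dimensional, and gives the result. ∎

Write $m_p(G)$ for the largest order of a finite $p$-subgroup of a group $G$.

**Proof of Theorem B.** We prove both assertions together by induction on $m_p(G)$.

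Let $H$ be the stabiliser of a simplex $F_0\le\dots\le F_j$ of $\mathcal N_\bullet$. Then $F_0$ is a nontrivial finite normal subgroup of $H$, so $m_p(H/F_0)<m_p(G)$. The kernel of $k[[H]]\to k[[H/F_0]]$ is nilpotent.

Filter modules by the powers of this kernel and apply the inductive hypothesis. It follows that $G_0(k[[H]])$ is generated by the $k[[H/F]]$ with $F$ finite. By nil-invariance, also $K_i(k[[H]])=0$ for $i<0$. The cofibre sequence
$$\mathbf K(k[[H]])\to\mathbf K(\mathcal D(H))\to\mathbf S(G/H)\tag{4}$$
now shows that $\mathbf S(G/H)$ is connective, and that its $\pi_0$ is generated by these permutation modules.

By Proposition 3.4, $\mathbf S(G/G)$ is connective, and its $\pi_0$ is a quotient of $\pi_0\mathbf S(\mathcal N_0)$. So its $\pi_0$ is generated by the $k[[G/F]]$. This includes the initial case $m_p(G)=1$, in which $\mathcal N_\bullet$ is empty.

Finally, apply (4) with $H=G$. The map $G_0(k[[G]])\to\pi_0\mathbf S(G/G)$ is onto, since its image contains the generators just found. Its kernel is generated by the free module, since $k[[G]]$ is local. This proves the first assertion. The surjectivity, together with connectivity of the last two terms of (4), proves the second. ∎

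## 4. Von Neumann ranks

Von Neumann rank is unchanged when a matrix is regarded over a larger group. It is multiplied by the index under restriction to a finite-index subgroup [Lü]. We also use two approximation theorems.

* **Jaikin-Zapirain [J].** Let $\Gamma$ be finitely generated, and let $(\Gamma_i)$ be a descending chain of normal subgroups with trivial intersection and sofic quotients. Then $\operatorname{rk}_{\Gamma/\Gamma_i}(A)\to\operatorname{rk}_\Gamma(A)$ for every matrix $A$ over $\mathbb C\Gamma$. We apply this to the group generated by the support of $A$. Our quotients are residually finite, hence sofic.
* **Harris [BLLS, Theorem 2.1].** Let $G\le\mathrm{GL}_n(\mathbb Z_p)$ be closed, with principal congruence subgroups $G_i$ and an open uniform subgroup $N$. For a finitely generated $\mathbb Z_p[[G]]$-module $M$,
$$\frac{\dim_{\mathbb Q_p}(M_{G_i}[1/p])}{[G:G_i]}\longrightarrow\frac{\operatorname{rank}_{\mathbb Z_p[[N]]}M}{[G:N]}.$$

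**Proposition 4.1.** *If $G$ is a $p$-adic analytic pro-$p$ group, then $m_p(G)\operatorname{rk}_G(A)\in\mathbb Z$ for every matrix $A$ over $\mathbb CG$.*

*Proof.* Fix a field isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. It does not affect ranks over finite quotients of $G$. After scaling, $A$ has coefficients in the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$. Let $\varpi$ be a uniformiser and $k$ the residue field.

Let $M$ be the cokernel of $A:\mathcal O[[G]]^s\to\mathcal O[[G]]^t$, and let $N$ be open and uniform. The ring $\mathcal O[[N]]$ is Noetherian, local, and of finite global dimension. So $M$ has a finite free resolution over it. Let $e$ be the alternating sum of the ranks. The two approximation theorems give
$$t-\operatorname{rk}_G(A)=e/[G:N].$$

For finitely generated $k[[G]]$-modules, put $\rho=\operatorname{rank}_{k[[N]]}/[G:N]$. Reducing the resolution modulo $\varpi$ gives
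$$e/[G:N]=\rho(M/\varpi M)-\rho(M[\varpi]).$$
The function $\rho$ is additive. Also $\rho(k[[G/F]])=1/|F|$ for finite $F$, since $N$ acts freely on $G/F$. Theorem B finishes the proof. ∎

Call a profinite group $G$ **$p$-admissible** if it has closed normal subgroups $K_1\ge K_2\ge\cdots$ with trivial intersection, such that each $G/K_i$ is $p$-adic analytic and each $K_1/K_i$ is a torsion-free pro-$p$ group. Then $K_1$ is torsion-free, $m_p(G)$ is finite, and $G$ is virtually pro-$p$. Closed subgroups of $p$-admissible groups are $p$-admissible.

**Proposition 4.2.** *If $G$ is $p$-admissible, then $m_p(G)\operatorname{rk}_G(A)\in\mathbb Z_{(p)}$ for every matrix $A$ over $\mathbb CG$.*

*Proof.* A Sylow pro-$p$ subgroup has finite index prime to $p$. By restriction, we may assume that $G$ is pro-$p$. Put $m=m_p(G)$.

We claim that $m_p(G/K_i)\le m$ for large $i$. The transition maps between the $G/K_i$ are injective on finite subgroups. So if the claim fails, a single group $P$ of order $pm$ embeds in every $G/K_i$.

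The set of embeddings $P\to G/K_i$ is compact: a homomorphism is injective exactly when it sends $P\setminus\{1\}$ outside a fixed open torsion-free subgroup. These nonempty compact sets form an inverse system. A point of the limit embeds $P$ in $G$, a contradiction.

By Proposition 4.1, $m\operatorname{rk}_{G/K_i}(A)\in\mathbb Z$ for large $i$. Now take the limit. ∎

**Proof of Theorem A(4).** Proposition 4.2 controls the denominator at $p$. Let $N$ be an open normal torsion-free pro-$p$ subgroup. By Proposition 4.1, the denominator divides $[G:N]$. For $q\ne p$, a Sylow $q$-subgroup of $G/N$ lifts to $G$ by Schur–Zassenhaus, so its order divides $\operatorname{lcm}(G)$. ∎

Since $\bigcap_p\mathbb Z_{(p)}=\mathbb Z$, we also obtain the following.

**Corollary 4.3.** *Suppose $\operatorname{lcm}(\Gamma)<\infty$ and, for every prime $p$, the group $\Gamma$ embeds in a $p$-admissible group $G$ with $m_p(G)\mid\operatorname{lcm}(\Gamma)$. Then $\Gamma$ satisfies the Strong Atiyah Conjecture over $\mathbb C$.*

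The embeddings come from the following known results, which are also the starting point of [FN].

**Fact 4.4.** *Let $\pi$ be a finitely generated right-angled Artin group or a closed orientable surface group of genus at least two, and let $\Pi$ be its pro-$p$ completion.*

*(a) The maps $\operatorname{Aut}(\pi)\to\operatorname{Aut}(\Pi)$ and $\operatorname{Out}(\pi)\to\operatorname{Out}(\Pi)$ are injective.*

*(b) Both $\operatorname{Aut}(\Pi)$ and $\operatorname{Out}(\Pi)$ are $p$-admissible, with $K_1$ the kernel of the action on $\Pi^{\mathrm{ab}}$.*

Part (a) holds because $\pi$ is conjugacy $p$-separable and its pointwise inner automorphisms are inner; see [Pa] for surfaces and [To, Mi] for right-angled Artin groups.

For (b), take the Andreadakis–Johnson filtration, given by the kernels of the maps to $\operatorname{Aut}(\Pi/\gamma_{i+1}\Pi)$ and $\operatorname{Out}(\Pi/\gamma_{i+1}\Pi)$. It has trivial intersection, and its successive quotients are finitely generated free $\mathbb Z_p$-modules. For $\operatorname{Aut}$, they embed in the free modules $\operatorname{Hom}(\operatorname{gr}_1\Pi,\operatorname{gr}_{i+1}\Pi)$. For $\operatorname{Out}$, this is due to Asada [As] for surface and free groups, and to Fisher–Ng [FN, §3] for right-angled Artin groups.

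## 5. Right-angled Artin groups and SLₙ(ℤ)

Fix $p$. Put $a=\lfloor n/(p-1)\rfloor$, and let $\mu(n)$ be the $p$-part of $p^aa!$. The first half of the next lemma is the Minkowski–Schur bound; see [Se2].

**Lemma 5.1.** *Every finite $p$-subgroup of $\mathrm{GL}_n(\mathbb Q_p)$ has order at most $\mu(n)$. There is a subgroup $P_n\le\operatorname{Aut}(F_n)$ of order $\mu(n)$ acting faithfully on $\mathbb Z^n$.*

*Proof.* Let $P$ be such a subgroup, with character $\chi$. The cyclotomic polynomials of $p$-power order are irreducible over $\mathbb Q_p$. So the characteristic polynomial of an element of $P$ is a product of them. It follows that every nonidentity element has trace $n-pt$ for some integer $1\le t\le a$.

The virtual character $\prod_{t=1}^a(\chi-n+pt)$ vanishes off the identity and has degree $p^aa!$. Its inner product with the trivial character is an integer, so $|P|$ divides $p^aa!$.

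Now take $a$ copies of the graph with two vertices joined by $p$ edges. Wedge them at a vertex, together with $n-a(p-1)$ circles. The group $(\mathbb Z/p)\wr\operatorname{Sym}(a)$ acts on this graph, fixes the base vertex, and acts faithfully on homology. Let $P_n$ be a Sylow $p$-subgroup. ∎

**Proof of Theorem A(2).** Let $\Theta$ be the defining graph of $\pi$, with vertex set $V$. The relation $u\le v$ defined by $\operatorname{lk}(u)\subseteq\operatorname{st}(v)$ is a preorder. Let $V_1,\dots,V_s$ be its equivalence classes, of sizes $n_1,\dots,n_s$. Each class spans a complete or edgeless graph, and a vertex outside a class is adjacent to all of it or none of it.

Order each class. Then $\operatorname{Aut}(\Theta)=\prod_i\operatorname{Sym}(V_i)\rtimes\Sigma$, where $\Sigma$ consists of the graph automorphisms that respect these orders.

Let $R\subseteq\operatorname{End}(\mathbb Z_p^V)$ be the subring spanned by the matrix units $u\mapsto v$ with $u\le v$. Put $L=R^\times\rtimes\Sigma$. By the Laurence–Servatius theorem [Lau], $\operatorname{Aut}(\pi)$ is generated by graph automorphisms, inversions, partial conjugations, and transvections $u\mapsto uv$ with $u\le v$ and $u\ne v$. Hence it acts on $\Pi^{\mathrm{ab}}$ through $L$.

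Let $G$ be the preimage of $L$ in $\operatorname{Aut}(\Pi)$ or $\operatorname{Out}(\Pi)$, as appropriate. It is $p$-admissible and virtually torsion-free. The map
$$G\longrightarrow\Bigl(\prod_i\mathrm{GL}_{n_i}(\mathbb Z_p)\Bigr)\rtimes\Sigma$$
has torsion-free kernel, because $K_1$ and unipotent groups over $\mathbb Z_p$ are torsion-free. By Lemma 5.1, $m_p(G)$ divides $|\Sigma|\prod_i\mu(n_i)$.

On the other hand, $P_{n_i}$ acts on the free or free abelian group $\langle V_i\rangle$. This action extends to $\pi$ by fixing the other vertices. We obtain a subgroup $(\prod_iP_{n_i})\rtimes\Sigma$ of $\operatorname{Aut}(\pi)$ of order $|\Sigma|\prod_i\mu(n_i)$. It acts faithfully on homology, so it also embeds in $\operatorname{Out}(\pi)$. Corollary 4.3 applies. ∎

**Proof of Theorem A(3).** We apply Corollary 4.3 with $G=\mathrm{SL}_n(\mathbb Z_p)$. For odd $p$, the image of $P_n$ lies in $\mathrm{SL}_n(\mathbb Z)$. For $p=2$, a subgroup of index at most two does. So it suffices to show that a subgroup $P\le\mathrm{GL}_n(\mathbb Q_2)$ of order $\mu(n)$ contains a reflection.

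Decompose $\mathbb Q_2^n$ into blocks permuted by $P$, such that the stabiliser of each block $W$ acts through an irreducible primitive group $P_W$. Then $P$ embeds in a product of wreath products of the $P_W$ with permutation $2$-groups. By Lemma 5.1, $P$ equals this product and $|P_W|=\mu(w)$, where $w=\dim W$.

By Clifford's theorem, every abelian normal subgroup of $P_W$ acts homogeneously. It is therefore cyclic, of order at most $2w$. By [Go, Theorem 5.4.10], $P_W$ is cyclic, generalised quaternion, or dihedral or semidihedral of order at least $16$. In particular $|P_W|\le4w$.

This excludes $w\ge3$, where $\mu(w)>4w$. If $w=2$, then $P_W$ is quaternion of order $8$. That is impossible, because the Hamilton quaternions do not split over $\mathbb Q_2$. Thus every block is a line with $P_W=\{\pm1\}$, and $P$ contains a reflection. ∎

## 6. Pro-p Nielsen realisation

Let $\Pi$ be as in Theorem C. We use these standard facts [Se3, I.4.5; NSW, Chapter III]. The group $\Pi$ is a centreless orientable Poincaré duality group of dimension two. Its open subgroups are again pro-$p$ surface groups. Its closed subgroups of infinite index have cohomological dimension at most one.

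Write $\operatorname{Aut}^+(\Pi)$ and $\operatorname{Out}^+(\Pi)$ for the subgroups acting trivially on $H_2(\Pi,\mathbb Z_p)$. An element of $\operatorname{Aut}^+(\Pi)$ also acts trivially on $H_2(U,\mathbb Z_p)$ for each invariant open subgroup $U$, since this group injects into $H_2(\Pi,\mathbb Z_p)$.

An automorphism $\sigma$ that fixes an open normal subgroup $U$ pointwise is trivial. Indeed, each $x^{-1}\sigma(x)$ centralises $U$, and open subgroups are centreless.

**Lemma 6.1.** *An element $\sigma\in\operatorname{Aut}^+(\Pi)$ of order $p$ fixes no nontrivial element of $\Pi$.*

*Proof.* Put $C=\langle\sigma\rangle$. Let $U$ be an invariant open subgroup, and put $G=U\rtimes C\le\operatorname{Aut}(\Pi)$. Every nontrivial finite subgroup $C'$ of $G$ has order $p$, and its normaliser is $C'\times C_U(C')$. By the preceding remark, $C_U(C')$ is not open, so it has cohomological dimension at most one.

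Apply Lemma 2.2(c) to $X=\bigsqcup_{(C')}G/N_G(C')$, the space of subgroups of order $p$. Each $C'$ fixes only itself. By Shapiro's lemma,
$$H^n(G,\mathbb F_p)\xrightarrow{\ \cong\ }\bigoplus_{(C')}H^n(C'\times C_U(C'),\mathbb F_p)\qquad(n\gg0).\tag{5}$$

We claim that $\widehat H^0(C,H^1(U,\mathbb Z_p))=0$. The indecomposable $\mathbb Z_pC$-lattices are $\mathbb Z_p$, $\mathbb Z_p[\zeta_p]$ and $\mathbb Z_pC$. If the claim fails, $H^1(U,\mathbb Z_p)$ therefore has a trivial direct summand. By Poincaré duality, there are then invariant classes $\varphi,\psi$ whose product generates $H^2(U,\mathbb Z_p)$.

Extend $\varphi,\psi$ to homomorphisms $G\to\mathbb Z_p$. These kill every finite subgroup. So the reduction of $\varphi\psi$ modulo $p$ restricts to zero on each $C'\times C_U(C')$.

Let $b\in H^2(G,\mathbb F_p)$ be inflated from a generator of $H^2(C,\mathbb F_p)$. In the Hochschild–Serre spectral sequence, $b^n\varphi\psi$ is represented by a nonzero element of $H^{2n}(C,H^2(U,\mathbb F_p))$. No differential hits the top row, so $b^n\varphi\psi\ne0$ for every $n$. This contradicts (5) and proves the claim.

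By duality, $\widehat H^0(C,U^{\mathrm{ab}})=0$ for every invariant open $U$. Suppose $\sigma$ fixes $z\ne1$. The invariant open subgroups containing $z$ intersect in $\overline{\langle z\rangle}\cong\mathbb Z_p$. The inverse limit of their abelianisations is thus the trivial module $\mathbb Z_p$. Tate cohomology commutes with inverse limits of profinite modules, so $\widehat H^0(C,\mathbb Z_p)=0$, a contradiction. ∎

**Proof of Theorem C.** Let $G\le\operatorname{Aut}^+(\Pi)$ be the preimage of $P$. Put $\Lambda=\mathbb Z_p[[G]]$, with augmentation ideal $\mathfrak a$. We show that $G$ is the pro-$p$ completion of a Fuchsian group.

**Step 1: finite subgroups.** If $D\ne1$ is finite, then $N_G(D)\cap\Pi$ centralises $D$. It is trivial by Lemma 6.1, so $N_G(D)$ is finite. In particular, nontrivial maximal finite subgroups are self-normalising.

Distinct maximal finite subgroups intersect trivially. Otherwise, choose $F_1\ne F_2$ with $D=F_1\cap F_2\ne1$ as large as possible. A maximal finite subgroup containing $N_G(D)$ meets each $F_i$ in a group strictly larger than $D$. It must then equal both, which is impossible.

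Let $C_1,\dots,C_r$ represent the conjugacy classes of nontrivial maximal finite subgroups, and put $m_j=|C_j|$. Define
$$X=G\sqcup\bigsqcup_jG/C_j,\qquad I=\ker(\mathbb Z_p[[X]]\to\mathbb Z_p).$$
Every nontrivial finite subgroup has exactly one fixed point in $X$. The module $I$ is $p$-torsion-free and of type $FP_\infty$. By Lemma 2.2(c), applied to $I/pI$, it is projective over each finite subgroup and its minimal free resolution over $\Lambda$ is finite.

**Step 2: duality.** By Shapiro's lemma and Poincaré duality, $\operatorname{Ext}^i_\Lambda(\mathbb Z_p,\Lambda)$ vanishes for $i\ne2$. For $i=2$, it is $H^2(\Pi,\mathbb Z_p)\cong\mathbb Z_p$ with the conjugation action, which is trivial by hypothesis.

Also $\operatorname{Ext}^i_\Lambda(\mathbb Z_p[[X]],\Lambda)=0$ for $i>0$, and the $\Lambda$-dual of $\mathbb Z_p[[X]]$ is the corresponding right permutation module. Consequently
$$\operatorname{Ext}^1_\Lambda(I,\Lambda)=\mathbb Z_p,\qquad\operatorname{Ext}^i_\Lambda(I,\Lambda)=0\quad(i\ge2).\tag{6}$$
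If the minimal resolution has length $\ell$, then the rank of its last term is the minimal number of generators of $\operatorname{Ext}^\ell_\Lambda(I,\Lambda)$. So it has the form
$$0\to\Lambda\to\Lambda^b\to I\to0.\tag{7}$$

Dualising gives an exact sequence of right modules
$$0\to\mathbb Z_p[[X]]\to\Lambda^b\to\Lambda\to\mathbb Z_p\to0.$$
Hence
$$C_j^{\mathrm{ab}}=\widehat H^{-2}(C_j,\mathbb Z_p)\cong\widehat H^0(C_j,\mathbb Z_p[[X]])=\mathbb Z/m_j,$$
and $C_j$ is cyclic.

Let $d$ be the minimal number of generators of $G/\langle\!\langle C_1,\dots,C_r\rangle\!\rangle$. The exact sequence
$$\bigoplus_jH_1(C_j,\mathbb F_p)\to H_1(G,\mathbb F_p)\to\mathbb F_p\otimes_\Lambda I\to\mathbb F_p^{r+1}\to\mathbb F_p\to0$$
gives $b=d+r$. Splicing (7) with the definition of $I$ gives a finite free resolution of $\mathbb Z_p$ over $\mathbb Z_p[[\Pi]]$. Its Euler characteristic is
$$2-2g=|P|\Bigl(2-d-\sum_j(1-1/m_j)\Bigr).\tag{8}$$

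**Step 3: a presentation.** Let $\Phi$ be the free pro-$p$ group on $y_1,\dots,y_d,x_1,\dots,x_r$. Map it onto $G$, sending $x_j$ to a generator of $C_j$ and the $y_i$ to lifts of generators of the quotient above. Let $R$ be the kernel. Fox derivatives give the exact sequence [NSW, §5.6]
$$0\to R^{\mathrm{ab}}\to\Lambda^{d+r}\to\mathfrak a\to0,$$
in which the basis elements map by $e_i\mapsto y_i-1$ and $f_j\mapsto x_j-1$.

Let $o\in G\subseteq X$ and $o_j\in G/C_j$ be the base points. Map a second copy of $\Lambda^{d+r}$ to $I$ by $e_i\mapsto(y_i-1)o$ and $t_j\mapsto o-o_j$. The inclusion $\mathfrak a o\subseteq I$ is covered by the map
$$e_i\mapsto e_i,\qquad f_j\mapsto(x_j-1)t_j.$$
The cokernel of this map is $\bigoplus_j\mathbb Z_p[[G/C_j]]$, which maps isomorphically to $I/\mathfrak a o$. Its kernel is generated by the elements $(1+x_j+\dots+x_j^{m_j-1})f_j$, which are the images of $x_j^{m_j}\in R$.

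Thus $\Lambda^{d+r}\to I$ is onto. By the snake lemma, its kernel is $R^{\mathrm{ab}}$ modulo the submodule generated by the $x_j^{m_j}$. Since $b=d+r$, this surjection is a projective cover, and (7) shows that its kernel is free of rank one. Choose $w\in R$ representing a generator. Then $w$ and the $x_j^{m_j}$ normally generate $R$. Moreover, (6) says that
$$\frac{\partial w}{\partial y_i}\quad(1\le i\le d),\qquad\frac{\partial w}{\partial x_j}(x_j-1)\quad(1\le j\le r)\tag{9}$$
generate $\mathfrak a$ as a right ideal.

**Step 4: the leading term of $w$.** Since the elements (9) lie in $\mathfrak a$, each $y_i$ has exponent sum zero in $w$. Let $n_j\in\mathbb Z_p$ be the exponent sum of $x_j$.

Give each $y_i$ weight one and each $x_j$ weight two, and let $(\Phi_n)$ be the resulting central filtration. Explicitly, $\Phi_1=\Phi$, the closed subgroup $\Phi_2$ is generated by $[\Phi,\Phi]$ and the $x_j$, and $\Phi_n=\prod_{s+t=n}\overline{[\Phi_s,\Phi_t]}$ for $n\ge3$. Then
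$$w\equiv\prod_{i<l}[y_i,y_l]^{c_{il}}\prod_jx_j^{n_j}\pmod{\Phi_3}$$
for an alternating matrix $c$ over $\mathbb Z_p$.

The elements (9) span
$$\mathfrak a/(\mathfrak a^2+p\mathfrak a)=H_1(G,\mathbb F_p)=\mathbb F_p^d\oplus\Bigl(\mathbb F_p^r\big/\bigl\langle\textstyle\sum_j n_jx_j\bigr\rangle\Bigr).$$
The last $r$ of them map to the vectors $n_jx_j$. The first $d$ project, up to sign, to the rows of $c$ in $\mathbb F_p^d$. Therefore $c$ is invertible modulo $p$, and the $n_jx_j$ span the second summand.

Each $n_j$ is a unit. Otherwise, the $j$-th coordinate would be a nonzero functional on the second summand that kills every $n_lx_l$.

So $d=2h$ is even. Choose a symplectic basis for $c$, and replace $x_j$ by $x_j^{n_j}$. We obtain a basis $a_i,b_i,x_j$ of $\Phi$ with
$$w\equiv w_0(a,b,x):=\prod_{i=1}^h[a_i,b_i]\prod_{j=1}^rx_j\pmod{\Phi_3}.$$

**Step 5: normal form.** We use successive approximation, as in the classification of Demushkin groups [Lab]. Suppose $w\equiv w_0$ modulo $\Phi_n$, where $n\ge3$. Replace $a_i,b_i,x_j$ by $a_iu_i,\ b_iv_i,\ z_j^{-1}x_jz_j$, with $u_i,v_i\in\Phi_{n-1}$ and $z_j\in\Phi_{n-2}$. This changes $w_0$, in $\Phi_n/\Phi_{n+1}$, by
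$$\sum_i\bigl([u_i,b_i]+[a_i,v_i]\bigr)+\sum_j[x_j,z_j].$$
The associated graded Lie algebra is generated by the classes of the $a_i,b_i,x_j$. By the Jacobi identity, every element of degree $n$ has the displayed form. We can therefore arrange $w\equiv w_0$ modulo $\Phi_{n+1}$.

These substitutions converge to a basis in which $w=w_0$. The closed normal subgroup generated by the $x_j^{m_j}$ is unchanged. Hence $G$ is the pro-$p$ completion of
$$\Delta=\Bigl\langle a_i,b_i,x_j\ \Bigm|\ \prod_i[a_i,b_i]\prod_jx_j,\ \ x_j^{m_j}\Bigr\rangle.$$

By (8), this signature has negative Euler characteristic, so $\Delta$ is a cocompact Fuchsian group. The surjection $\Delta\to P$ is injective on each $\langle x_j\rangle$. Its kernel $\pi'$ is therefore torsion-free, and is a surface group of genus $g$ by (8).

Since $\Delta/\pi'$ is a finite $p$-group, the pro-$p$ completion of $\pi'$ is $\ker(G\to P)=\Pi$. Under this identification, the action of $P$ on $\mathbb H^2/\pi'\cong S_g$ induces the given outer action. ∎

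## 7. Mapping class groups

We now prove Theorem A(1). Let $S$ have genus $g$ and $n$ marked points.

### Empty boundary

If $2-2g-n\ge0$, then $\operatorname{Mod}(S)$ is finite or is $\mathrm{SL}_2(\mathbb Z)$, and the conjecture holds.

If $n=0$ and $g\ge2$, then $\operatorname{Mod}(S)$ embeds in the $p$-admissible group $\operatorname{Out}^+(\Pi)$ by Fact 4.4. Theorem C shows that $m_p(\operatorname{Out}^+(\Pi))$ divides $\operatorname{lcm}(\operatorname{Mod}(S))$. Corollary 4.3 applies.

Now suppose $n\ge1$ and $2-2g-n<0$, and fix $p$. The fundamental group of the complement of the marked points is free, hence residually $p$. Choose a finite $p$-group quotient $D$, with characteristic kernel, in which every peripheral loop has order at least four. This defines a regular branched cover $S'\to S$ with deck group $D$, branched exactly at the marked points. Since
$$\chi(S')/|D|\le2-2g-3n/4<0,$$
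the surface $S'$ has genus at least two.

Every mapping class of $S$ lifts. By the Birman–Hilden theorem [BH, MH], the lifts form a subgroup $\widetilde\Gamma\le\operatorname{Mod}(S')$ with $\widetilde\Gamma/D\cong\operatorname{Mod}(S)$. Let $\Pi$ be the pro-$p$ completion of $\pi_1(S')$, and let $G$ be the normaliser of $D$ in $\operatorname{Out}^+(\Pi)$. Then $G$ is $p$-admissible and contains $\widetilde\Gamma$.

Let $P\le G$ be a finite $p$-subgroup of largest order. It contains $D$. By Theorem C, $P$ acts faithfully and preserving orientation on a surface $S''\cong S'$, with its given character on first homology.

By the Lefschetz formula, each nonidentity element of $D$ has the same number of fixed points on $S''$ as on $S'$. Point stabilisers are cyclic. So downward induction on subgroups shows that each nontrivial subgroup of $D$ is the stabiliser of equally many points in the two actions. It follows that $S''/D$ has $n$ branch points and, by Riemann–Hurwitz, genus $g$.

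The finite group $P/D$ acts faithfully on this marked surface. Since $2-2g-n<0$, it embeds in $\operatorname{Mod}(S)$. Therefore
$$m_p(G)\ \text{ divides }\ |D|\cdot\operatorname{lcm}(\operatorname{Mod}(S)).$$

Let $A$ be a matrix over $\mathbb C[\operatorname{Mod}(S)]$, with a lift $\widetilde A$ over $\mathbb C\widetilde\Gamma$. For the central idempotent $e=|D|^{-1}\sum_{\delta\in D}\delta$, we have
$$\operatorname{rk}_{\operatorname{Mod}(S)}(A)=|D|\operatorname{rk}_{\widetilde\Gamma}(e\widetilde A).$$
Proposition 4.2 gives $\operatorname{lcm}(\operatorname{Mod}(S))\operatorname{rk}_{\operatorname{Mod}(S)}(A)\in\mathbb Z_{(p)}$. This holds for every $p$, so the number is an integer.

### Nonempty boundary

Glue a one-holed surface of genus two to each boundary component, obtaining a closed marked surface $S^+$. The map $\operatorname{Mod}(S)\to\operatorname{Mod}(S^+)$ is injective by [FM, Theorem 3.18]; the case of an unmarked annulus is immediate.

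Fix $p$ and take the branched cover $S'\to S^+$ constructed above, or the trivial cover if there are no marked points. Let $T'$ be a component of the preimage of one of the added pieces, and choose a base point in $T'$.

Each homeomorphism supported in $S$ has a unique lift that is the identity on $T'$. This gives a homomorphism $\operatorname{Mod}(S)\to\operatorname{Aut}(\pi_1S')$, which is injective by the Birman–Hilden theorem. Since $T'$ has positive genus, the image fixes a nontrivial element $z\in\pi_1S'$.

Thus $\operatorname{Mod}(S)$ embeds in the stabiliser $G$ of $z$ in $\operatorname{Aut}^+(\Pi)$, where $\Pi$ is the pro-$p$ completion of $\pi_1S'$. The group $G$ is $p$-admissible, and $m_p(G)=1$ by Lemma 6.1. By Proposition 4.2, every von Neumann rank over $\operatorname{Mod}(S)$ lies in $\mathbb Z_{(p)}$ for every $p$, and so is an integer. This completes the proof of Theorem A. ∎
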